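\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\T}{\mathbf T}
\newcommand{\mf}{\mathfrak}\newcommand{\mc}{\mathcal}\newcommand{\wt}{\widetilde}
\newcommand{\tG}{\widetilde G}\newcommand{\HH}{\mathrm H}
\newcommand{\la}{\mathrm{la}}\newcommand{\eps}{\varepsilon}
\newcommand{\Drig}{D_{\mathrm{rig}}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\Sen}{Sen}
\DeclareMathOperator{\Rey}{Rey}\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\cores}{cor}\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Ex}{Ex}\DeclareMathOperator{\pr}{pr}
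\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Frob}{Frob}

\title{Jacquet modules over CM fields and paraboline representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a CM field containing an imaginary quadratic field in which $p$ splits. Suppose that an irreducible Galois representation occurs in a derived Jacquet module of the completed cohomology of $\GL_n/F$, for an arbitrary parabolic subgroup. We prove that its $(\varphi,\Gamma)$-modules above $p$ carry flags of the corresponding shape, with the predicted determinants. No algebraicity is imposed on the action of the Levi subgroup. In particular, finite slope at a single place implies triangulinity at that place. The main new ingredient is an interpolation theorem for flags, in which exponentially fast approximation replaces Zariski density of classical points.
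\end{abstract}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article concerns the Galois representations that appear in Jacquet modules of the completed cohomology of $\GL_n$ over a CM field. McDonald \cite[Theorem 1.1]{McD} treated the Borel subgroup, showing that the points of Fu's eigenvarieties \cite{Fu} are trianguline above $p$ after localisation at a non-Eisenstein, decomposed generic maximal ideal. We extend that theorem to every parabolic subgroup. The Levi subgroup may act through an arbitrary locally analytic representation, and the two residual hypotheses are replaced by irreducibility in characteristic zero.

We first fix notation; details are in \S\ref{sec:prelim}. Let $F$ be an imaginary CM field, $n\ge2$, and $E/\Q_p$ a large finite extension. Let $Q=\prod_{v\mid p}Q_v=MN$ be a block upper triangular parabolic subgroup of $\GL_n(F\otimes\Q_p)$. We allow $Q_v=\GL_n(F_v)$. Let $Z$ be the centre of $M$, let $N_0$ be the group of integral points of $N$, and put $Z^+=\{z\in Z:zN_0z^{-1}\subset N_0\}$. If $\Pi$ is the usual complex computing completed cohomology at some tame level, then
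\[
\mc H^i_Q=\HH^i(\Pi^{\la,N_0})
\]
carries spherical Hecke operators, and operators $U_z=\sum_{\gamma\in N_0/zN_0z^{-1}}\gamma z$ for $z\in Z^+$.

Let $\rho:\Gal_F\to\GL_n(E)$ and $\delta:Z\to E^\times$ be continuous. We say that $(\rho,\delta)$ \emph{occurs in} $\mc H^i_Q$ if the Hausdorff quotient of $\mc H^i_Q$ contains a Hecke eigenvector $\bar\eta\ne0$, with attached Galois representation $\rho$, such that $U_z\bar\eta=\delta(z)\bar\eta$ for all $z\in Z^+$. These are the eigenvectors of the derived Jacquet module, by which we mean the finite slope part of that quotient. If $Q_v$ stabilises a flag with dimensions $0=a_0<a_1<\dots<a_r=n$, put
\begin{equation}\label{eq:Delta}
\nu_j(y)=\mathrm{diag}(y1_{a_j},1_{n-a_j}),\qquad
\Delta_j=(\delta\circ\nu_j)\,\eps^{-a_j(a_j-1)/2}:F_v^\times\to E^\times,
\end{equation}
where $\eps$ is the cyclotomic character. Write $\rho_v=\rho|_{\Gal_{F_v}}$.

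\begin{theorem}\label{thm:main}
Assume that $F$ contains an imaginary quadratic field in which $p$ splits. Suppose that $(\rho,\delta)$ occurs in $\mc H^i_Q$ for some $i$, and that $\rho$ is absolutely irreducible. Let $v\mid p$.
\begin{enumerate}
\item After enlarging $E$, there are saturated sub-$(\varphi,\Gamma)$-modules $D_1\subset\dots\subset D_r=\Drig(\rho_v)$ with
\[
\operatorname{rank}D_j=a_j,\qquad \det D_j\simeq\mc R\Big(\Delta_j\prod_{\tau:F_v\to E}\tau^{-k_{j,\tau}}\Big),
\]
where the $k_{j,\tau}$ are nonnegative integers and $k_{r,\tau}=0$.
\item The eigenvector $\bar\eta$ has the infinitesimal character at $v$ given by the Sen weights of $\rho_v$. In the notation of \S\ref{sec:notation}, $\mc C_\tau(X)\bar\eta=\Sen_\tau(\rho_v)(X)\bar\eta$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Keep these hypotheses. Whatever $Q$ is at the other places above $p$, including the conjugate place $v^c$, the following hold.
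\begin{enumerate}
\item If $Q_v$ is the Borel subgroup and $\delta_v=(\delta_1,\dots,\delta_n)$, then $\rho_v$ is trianguline with parameter $(\delta_j\eps^{1-j})_j$ up to an algebraic character. Its $\tau$-Sen weights are the numbers $\mathrm{wt}_\tau(\delta_j)+j-1$.
\item If $\Drig(\rho_v)$ is absolutely irreducible, then $Q_v=\GL_n(F_v)$.
\end{enumerate}
\end{corollary}

McDonald's theorem follows by taking the Borel subgroup at all places simultaneously. To our knowledge the one-place statement is new already for $\GL_2$ over an imaginary quadratic field. There it also applies to Emerton's underived Jacquet module of $\wt\HH^1$, by Lemma \ref{lem:interior}(2).

\subsection{History}
Kisin \cite{Ki} found crystalline periods on the eigencurve. Kedlaya--Pottharst--Xiao \cite{KPX} and Liu \cite{Liu} showed how triangulations propagate from a Zariski dense set of classical points. Hansen \cite{Han} conjectured triangulinity for $\GL_n$, where classical points need not be dense. McDonald overcame this by embedding the eigenvariety into one for the unitary group $U(n,n)$.

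For other parabolic subgroups, eigenvarieties were constructed by Hill--Loeffler \cite{HL} and Barrera Salazar--Williams \cite{BW}. For definite unitary groups, Breuil--Ding \cite{BD} and Huang \cite{Hu} related them to $(\varphi,\Gamma)$-modules with a partial flag, which are called \emph{paraboline}. All these constructions fix a finite-dimensional type for the derived group of $M$. They therefore see only part of Emerton's Jacquet module \cite{Em}, and their weight spaces are commutative.

\subsection{Proof method}
Without such a type, the weight space is replaced by the distribution algebra of a noncommutative group. Slope decompositions are then unavailable, and density of classical points in the finite slope part is not formal. For example, a nonzero nilpotent element of $\mf{sl}_2$ is nilpotent on every finite-dimensional representation, but has positive spectral radius in the Banach completions of the distribution algebra. We proceed in three steps.
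\begin{enumerate}
\item \emph{Degree shifting} (Theorem \ref{thm:shift}). We move the class into the middle degree cohomology of $U(n,n)$. Reordering the blocks of $Q$ reaches only some degrees. We reach the others by merging one block at $v$ with the factor at $v^c$, and shifting degrees inside the resulting Levi subgroup.
\item \emph{Interpolation} (Theorem \ref{thm:interp}). Roughly, a point has a flag if it is approximated to precision $p^{-cL}$ by algebras of points that have flags, and whose weights and slopes are $O(L)$. The proof combines elimination theory with a three circles estimate in the inverse of the $U_z$-eigenvalue.
\item \emph{Approximation} (Theorem \ref{thm:unitary}). Truncating Taylor series produces such approximations by cusp forms on $U(n,n)$.
\end{enumerate}

\subsection{Related work for CM fields}
Degree shifting goes back to \cite{ACC}. Proposition \ref{prop:boundary} adapts the constant term map and its section from \cite[\S4]{McD}. The use of interior classes on the Siegel stratum, and the final twisting argument, follow \cite{Sch,ACC,McD}. We use the vanishing theorem of A'Campo--Hevesi--Thorne--Whitmore \cite{AHTW} in place of that of Caraiani--Scholze \cite{CS}, and this is why no residual genericity is needed. Part (2) of Theorem \ref{thm:main} is a variant for $\mf n$-cohomology of a theorem of Ivan\v{c}i\'c--McDonald \cite{IM}, which builds on \cite{DPS}, and its proof is similar. The main contribution of this article is part (1).

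\subsection{Contents}
Section \ref{sec:prelim} collects facts on cohomology. Sections \ref{sec:shift}, \ref{sec:flags} and \ref{sec:unitary} carry out the three steps. Section \ref{sec:final} proves the main theorem and says what is left open.

\subsection{Notation and conventions}\label{sec:notation}
We enlarge $E$ freely, write $\mc O$ for its ring of integers, and take $|p|=p^{-1}$ on $E$. The Artin map sends uniformisers to geometric Frobenius elements, and we use it to identify characters. The character $\eps$ has Sen weights $-1$, and $\mathrm{wt}_\tau(\tau)=-1$. We write $\Sen_\tau(V)$ for the monic polynomial whose roots are the $\tau$-Sen weights of $V$. The rank one modules $\mc R(\Delta)$ are those of \cite[\S6.2]{KPX}.

Lie algebras of $p$-adic groups are taken over $\Q_p$ and denoted by gothic letters. The Capelli polynomial $\mc C(X)\in Z(\mf{gl}_m)[X]$ acts in highest weight $\mu$ by $\prod_{j}(X+\mu_j-j+1)$. Its coefficients lie in the enveloping algebra of $\mf{gl}_m(\Z)$. We write $\mc C_\tau$ for its copy in the $\tau$-factor.

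\section{Preliminaries on cohomology}\label{sec:prelim}

From now on $F$ and $p$ are as in Theorem \ref{thm:main}.

\subsection{Groups and complexes}
Let $\tG=U(n,n)$ be the quasi-split unitary group over $F^+$, with Siegel parabolic $P=GU$ and $G=\mathrm{Res}_{F/F^+}\GL_n$, as in \cite[\S2.2]{ACC}. Let $\bar U$ be opposite to $U$. Put $d=n^2[F^+:\Q]$. The locally symmetric spaces $\wt X_K$ of $\tG$ have real dimension $2d$, and those of $G$ have dimension $d-1$. For a subgroup $H$ of $\tG$, put $H_p=H(F^+\otimes\Q_p)$ and let $H_0$ be its group of integral points.

Pullback to a smaller tame level is split injective. So we take all tame levels to be induced by one neat principal congruence subgroup of $\tG$. Let $\Sigma$ be a finite set of rational primes containing $p$, the primes dividing the level, and the primes at which $F$ or $\rho$ ramifies. Let $\T$ and $\wt\T$ be the spherical Hecke algebras over $\mc O$ of $G$ and $\tG$, formed at the places $w$ outside $\Sigma$ that are split over $F^+$. A semisimple representation of dimension $m$ is \emph{attached} to an eigensystem $x$ if each $\Frob_w$ has characteristic polynomial $\sum_j(-1)^jq_w^{j(j-1)/2}x(T_{w,j})X^{m-j}$. Let $\mc S:\wt\T\to\T$ be the unnormalised Satake map. If $\rho$ is attached to $x$, then by \cite[\S5]{NT} the representation attached to $x\circ\mc S$ is
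\[
\rho\oplus\rho',\qquad \rho'=\rho^{c,\vee}\eps^{1-2n}.
\]

Let $H$ be $G$, $P$ or $\tG$. Take the singular $\mc O$-cochains of the Borel--Serre compactifications for $H$, pass to the colimit over levels at $p$, complete $p$-adically, and invert $p$. This gives a complex $A_H$ of unitary Banach representations of $H_p$, on which tame Hecke operators act. The boundary and relative versions fit into a sequence
\[
0\to A_{H,c}\to A_H\to A_{H,\partial}\to0,
\]
which splits equivariantly in each degree. A triangulation gives a continuous $H_0$-equivariant homotopy equivalence between each of these complexes and a bounded complex of finite sums of copies of $C(H_0,E)$; see \cite[\S5]{Fu} and \cite[\S2]{McD}. We call the latter a \emph{finite model}. The complex $\Pi$ of the introduction is a finite model of $A_G$.

For a Lie subalgebra $\mf s$, we topologise $\HH^*(\mf s,A^\la)$ by the Chevalley--Eilenberg complex of a finite model, or of any homotopy equivalent bounded complex of admissible Banach representations. We use two facts.
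\begin{enumerate}
\item[(A)] A continuous equivariant quasi-isomorphism of such complexes induces homeomorphisms on $\HH^*(\mf s,(-)^\la)$. This follows from \cite[Theorem 7.1]{ST} and the open mapping theorem.
\item[(B)] $C^\la(H_0,E)$ is $\mf s$-acyclic \cite[Lemma 3.8]{Fu}. So $\HH^*(\mf s,A^\la)=\HH^*(A^{\la,\mf s})$ when $A$ has a finite model.
\end{enumerate}
In particular $\mc H^i_Q=\HH^i(\mf n,A_G^\la)^{N_0}$. It is a topological direct summand of $\HH^i(\mf n,A_G^\la)$, and it vanishes for $i\ge d$.

\subsection{Eigenvectors}
Call a class in $\mc H^i_Q$, or in its Hausdorff quotient, \emph{interior} if it comes from $\HH^i(A_{G,c}^{\la,N_0})$. Let $\rho$ be attached to $x$.

\begin{lemma}\label{lem:centre}
If $\T$ acts on $\bar\eta$ through $x$, then the centre of $G_p$ acts on $\bar\eta$ through $\det\rho\cdot\eps^{n(n-1)/2}$.
\end{lemma}
\begin{proof}
The finite id\`eles of $F$ act continuously on the Hausdorff quotient. The subgroup $F^\times$ acts trivially, since $(F\otimes\mathbf R)^\times$ is connected. A uniformiser at $w$ acts as $T_{w,n}$. Now apply Chebotarev's theorem.
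\end{proof}

Endomorphisms of the integral finite models of $A_G$ and $A_{G,\partial}$ are matrices over $\mc O[[G_0]]$, so their homotopy classes form compact rings. Let $\widehat\T$ be the closure of the image of $\T$ in the product of these two rings. It acts on cohomology compatibly with restriction to the boundary. For fixed $\bar\eta$ the map $T\mapsto T\bar\eta$ is continuous, so eigensystems extend to $\widehat\T$.

\begin{lemma}\label{lem:interior}
Assume that $\rho$ is absolutely irreducible.
\begin{enumerate}
\item Every eigenvector $\bar\eta$ with eigensystem $x$ is interior.
\item Suppose that $x$ is outside the $\widehat\T$-support of $\HH^j(A_G)$ for $j<i$; this is automatic if $i=1$. If $\HH^i(A_G)^{\la,N_0}$ has an eigenvector with eigenvalues $(x,\delta)$, then $(\rho,\delta)$ occurs in $\mc H^i_Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
The completed cohomology of each boundary stratum is induced from that of a proper Levi subgroup. Apply Scholze's construction of determinants to the factors of these Levi subgroups, as in \cite[\S V.4]{Sch}. It shows that every $\overline\Q_p$-point in the support of $\HH^*(A_{G,\partial})$ has reducible Galois representation. So some $T\in\widehat\T$ with $x(T)\neq0$ kills $\HH^*(A_{G,\partial})$. A power of $T$ then kills $\HH^*(\mf n,A_{G,\partial}^\la)$, which proves (1).

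In (2), the kernel and cokernel of the edge map $\mc H^i_Q\to\HH^i(A_G)^{\la,N_0}$ are killed by some $T$ with $x(T)\ne0$. The given eigenvector therefore lifts to a class $\eta$, and $T\bar\eta$ is a nonzero eigenvector. Finally, the eigensystems in $\HH^0(A_G)$ are attached to sums of characters.
\end{proof}

\subsection{Genericity and vanishing}
Let $\ell\notin\Sigma$ split completely in $F$. Call a representation of $\Gal_F$ \emph{generic at $\ell$} if, for every $w\mid\ell$, no two eigenvalues of $\Frob_w$ have ratio $\ell$. This is a condition in characteristic zero.

\begin{lemma}\label{lem:generic}
An absolutely irreducible $\rho$ is generic at some $\ell$.
\end{lemma}
\begin{proof}
The Zariski closure $\mathbf G$ of the image of $\rho\oplus\eps$ is reductive. As $\eps$ has infinite order, it is nontrivial on the identity component of the centre of $\mathbf G$, where $\rho$ is scalar. So the function $\prod_{a,b}(\alpha_a-\eps\alpha_b)$, with $\alpha_a$ the eigenvalues of $\rho$, is nonzero on $\mathbf G^0$.

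Let $F'$ be the Galois closure of $F$ over $\Q$. Form the sum of $\eps$ and the finitely many $\Gal_\Q$-conjugates of $\rho|_{\Gal_{F'}}$. The identity component of the Zariski closure of its image is irreducible, and surjects onto $\mathbf G^0$ through each conjugate. Hence all the conjugates of our function are simultaneously nonzero on a nonempty open subset of $\Gal_{F'}$. Chebotarev's theorem gives $\ell$.
\end{proof}

In terms of Satake parameters, put
\[
t_\ell=\prod_{\bar w\mid\ell}\ \prod_{a\ne b}(X_{\bar w,a}/X_{\bar w,b}-\ell)\in\wt\T,
\]
where $\bar w$ runs over places of $F^+$. The theorem stated in \cite[\S2.2]{AHTW} gives positive integers $b_1,b_2$, depending only on $n,F,\ell$, with the following property. For all $m$ and all principal levels at $p$, the operator $b_1t_\ell^{b_2}$ kills $\HH^j(\wt X_K,\mc O/p^m)$ for $j<d$, and kills $\HH^j_c(\wt X_K,\mc O/p^m)$ for $j>d$. That theorem concerns the similitude group, but $\wt X_K$ is open and closed in its Shimura variety, compatibly with $\wt\T$ \cite[\S2.1]{CS}.

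\begin{lemma}\label{lem:vanish}
Some power $t$ of $t_\ell$ is represented on a finite model $\wt\Pi$ of $A_{\tG}$ by a chain map $\theta$ vanishing in degrees $<d$, and on a finite model $\wt\Pi_c$ of $A_{\tG,c}$ by a chain map $\theta_c$ vanishing in degrees $>d$.
\end{lemma}
\begin{proof}
The dual of $\wt\Pi$ and the complex $\Hom_{\tG_0}(C(\tG_0,E),\wt\Pi_c)$ consist of finite free modules over $\mc O[[\tG_0]][1/p]$. They compute $(\varprojlim\HH_j)[1/p]$ and $(\varprojlim\HH^j_c)[1/p]$, the limits being over $K$ and $m$. So it suffices to iterate the following observation, after reindexing the second complex.

Let $C_\bullet$ be a complex of projective modules, $T$ a chain map killing $\HH_j$, and $\phi$ a chain map vanishing in degrees $<j$. Then $\phi(C_j)$ consists of cycles, so $T\phi|_{C_j}=\partial\sigma$ for some $\sigma:C_j\to C_{j+1}$. The map $T\phi-\partial\sigma-\sigma\partial$ vanishes in degrees $\le j$.
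\end{proof}

\section{Degree shifting}\label{sec:shift}

\subsection{A parabolic subgroup of the unitary group}
Fix $v\mid p$ and $0\le i<d$, and put $f=[F_v:\Q_p]$. The factor of $\tG_p$ below $v$ is $\GL(W'\oplus W)$. Here $W$ is the standard representation of $\GL_n(F_v)$, the space $W'$ is the conjugate dual of the standard representation of $\GL_n(F_{v^c})$, and the corresponding factor of $\mf u$ is $\Hom(W,W')$. Let $(W_j)$ be the flag stabilised by $Q_v$. Let $k\le r$ be maximal with $nfa_{k-1}\le i$, and put
\[
\wt W_j=W_j\quad(j<k),\qquad \wt W_j=W_j\oplus W'\quad(j\ge k),\qquad \wt a_j=\dim\wt W_j .
\]
Let $\wt Q=\wt M\wt N\subset\tG_p$ be the stabiliser of this coordinate flag. Thus $\wt M$ contains all the other factors of $\tG_p$. Let $\wt\nu_j(y)$ act by $y$ on $\wt W_j$ and by $1$ on the other coordinates. Let $\wt Z^+\subset Z^+$ be the monoid generated by the $\wt\nu_j(y)$ with $0<j<r$ and $0\ne y\in\mc O_{F_v}$.

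Put $\mf h_-=\wt{\mf n}\cap\bar{\mf u}$ and $\mf h_+=\wt{\mf q}\cap\mf u$. We have nilpotent Lie algebras
\[
\mf h_0=\mf h_-\oplus\mf n\ \subset\ \mf h_1=\wt{\mf n}+\mf n\ \subset\ \mf h=\mf h_-\oplus\mf n\oplus\mf h_+,
\]
and $\mf h=\wt{\mf n}\oplus\mf h'$ with $\mf h'=\mf h\cap\wt{\mf m}$. The codimensions of $\mf h_0$ in $\mf h_1$ and in $\mf h$ are $e_1=nf(n-a_k)$ and $e=d-nfa_{k-1}$. Since $n^2f\le d$, the choice of $k$ gives
\begin{equation}\label{eq:degrees}
i+e_1<d\le i+e.
\end{equation}
Define a character $\kappa$ of $\wt Z^+$ by $\kappa\circ\wt\nu_j=1$ for $j<k$, and $\kappa\circ\wt\nu_j=\eps^{-n(n-a_j)}$ for $j\ge k$. Let $\wt{\mc C}_\tau$, $\mc C_\tau$, $\mc C'_\tau$ be the Capelli polynomials for $W'\oplus W$, $W$, $W'$.

\subsection{A class on the boundary}
Let $\mf s\subset\mf s'$ be nilpotent Lie algebras, with $\mf s$ of codimension $c$. A generator $\omega$ of $\bigwedge^c(\mf s'/\mf s)^*$ is a cocycle. Extending a cochain arbitrarily and multiplying by $\omega$ therefore defines a corestriction
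\[
\cores:\HH^j(\mf s,-)\to\HH^{j+c}(\mf s',-).
\]
These maps are transitive for compatible choices of generators.

\begin{proposition}\label{prop:boundary}
Let $\eta\in\mc H^i_Q$ be interior. There are a class $\xi_1\in\HH^{i+e_1}(\mf h_1,A_{\tG,\partial}^\la)^{\wt N_0}$ and a continuous map $\ev:\HH^{i+e}(\mf h,A_{\tG,\partial}^\la)\to\HH^i(\mf n,A_G^\la)$ such that $\xi_\partial=\cores\xi_1$ satisfies
\[
\ev(TU_z\xi_\partial)=\kappa(z)\mc S(T)U_z\eta,\qquad
\ev(T\wt{\mc C}_\tau(X)\xi_\partial)=\mc S(T)\mc C_\tau(X)\mc C'_\tau(X-n)\eta
\]
for all $T\in\wt\T$ and $z\in\wt Z^+$.
\end{proposition}
\begin{proof}
Let $\Ind$ be unnormalised continuous induction from $P_p$ to $\tG_p$. Let $Y$ be the part of the Siegel stratum belonging to the trivial tame double coset. It is open in the boundary, and its closure is its Borel--Serre compactification. Let $A_Y$ be the complex of completed cochains of the boundary relative to the complement of $Y$. Pullback and restriction give maps
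\[
\Ind A_{G,c}\to\Ind A_{P,c}\xleftarrow{\ \sim\ }A_Y\to A_{\tG,\partial}\to\Ind A_P\xleftarrow{\ \sim\ }\Ind A_G .
\]
They commute with $\tG_p$ and with $\wt\T$, which acts on the outer terms through $\mc S$. The first backward arrow is a quasi-isomorphism by excision. The second is one because the completed cohomology of $U$ lies in degree zero; compare \cite[proof of Theorem 5.4.1]{ACC}. By (A), the map on Lie algebra cohomology induced by $\Ind A_{G,c}\to\Ind A_G$ factors continuously and equivariantly through the boundary. The classes constructed below lift to $\Ind A_{G,c}$, since $\eta$ is interior. So we may compute in $I=(\Ind A_G)^\la$.

Let $\phi$ be a locally constant, compactly supported function on $\bar U_p$. Send $a\in A_G^\la$ to the function supported on $P_p\bar U_p$ given by $b\bar u\mapsto\phi(\bar u)ba$. This map $A_G^\la\to I$ is $\mf g$-equivariant, and its image is killed by $\bar{\mf u}$. Hence it intertwines $\mc C_\tau(X)\mc C'_\tau(X-n)$ with $\wt{\mc C}_\tau(X)$. Inflate $\eta$ to $\mf h_0$, apply this map, and corestrict to $\mf h$. Call the result $\xi(\phi,\eta)$.

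To define $\ev$, restrict a cochain to $\mf n\oplus\mf h_+$, evaluate functions at $1$, and contract with a generator of $\bigwedge^e\mf h_+$. This is a chain map, because $\mf h_+$ is an abelian ideal of $\mf n\oplus\mf h_+$ acting trivially on $A_G$, and $\mf n$ acts nilpotently on it. For a suitable generator, $\ev\xi(\phi,\eta)=\phi(1)\eta$.

Take $\phi$ to be the characteristic function of $\bar U_0$. Let $\xi_1$ be the $\wt N_0$-average of the intermediate corestriction to $\mf h_1$. Then $\xi_\partial$ is the $\wt N_0$-average of $\xi(\phi,\eta)$. Write $\wt N_0=N_+N_{v,0}N_-$, the factors being its intersections with $U_p$, $G_p$ and $\bar U_p$. The map $\ev$ is invariant under $N_+$ and equivariant for $N_{v,0}$. The group $N_-$ acts on the classes $\xi(\phi,\eta)$ by translating $\phi$. Thus
\[
\ev\big(\gamma_+\gamma_0\gamma_-z\,\xi(\phi,\eta)\big)=\det(z\mid\mf h_+)^{-1}\,\phi(z^{-1}\gamma_-z)\,\gamma_0z\eta .
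\]
The class $U_z\xi_\partial$ is $[\wt N_0:z\wt N_0z^{-1}]$ times the $\wt N_0$-average of $z\xi(\phi,\eta)$. Averaging over $\gamma_-$ cancels the contribution of $N_-$ to this index. We obtain
\[
\ev(U_z\xi_\partial)=[N_+:zN_+z^{-1}]\det(z\mid\mf h_+)^{-1}U_z\eta=\kappa(z)U_z\eta .
\]
The construction is compatible with $T$ and with the Capelli polynomials, so both formulas follow.
\end{proof}

\subsection{Passing to the middle degree}
Write $\wt\HH^d=\HH^d(A_{\tG})$ and $\mathbf H=(\wt\HH^{d})^{\la,\wt N_0}$. Let $\mathbf H_!\subset\mathbf H$ be the image of $\HH^d(A_{\tG,c}^{\la,\wt N_0})$. Fix $t$ as in Lemma \ref{lem:vanish}.

\begin{theorem}\label{thm:shift}
Let $\eta\in\mc H^i_Q$ be interior, and let $\lambda_0$ be a continuous functional on $\mc H^i_Q$. For some $l$, there are $\xi\in(t\mathbf H_!)^{\oplus l}$ and a continuous functional $\lambda$ on $\mathbf H^{\oplus l}$ such that
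\begin{align*}
\lambda(TU_z\xi)&=\kappa(z)\,\lambda_0(\mc S(t^3T)U_z\eta)\qquad(T\in\wt\T,\ z\in\wt Z^+),\\
\lambda(\wt{\mc C}_\tau(X)\xi)&=\lambda_0(\mc S(t^3)\mc C_\tau(X)\mc C'_\tau(X-n)\eta).
\end{align*}
\end{theorem}
\begin{proof}
Put $J_?=A_{\tG,?}^{\la,\wt N_0}$ for $?=c,\emptyset,\partial$. For an $\mf h'$-module $J$, let $\mathsf C^qJ=\bigwedge^q\mf h'^*\otimes J$, and let $\mathsf Z^qJ$ be its subspace of Chevalley--Eilenberg cocycles. Applied termwise to $J_?$, these functors give complexes on which $\wt\T$, the $U_z$ and $Z(\wt{\mf g})$ act. Their cohomology can be computed on finite models. Inflation gives continuous equivariant maps
\[
\iota_q:\HH^j(\mathsf Z^qJ_\partial)\to\HH^{j+q}(\mf h,A_{\tG,\partial}^\la).
\]
By (B) for $\wt{\mf n}$ and for $\mf h$, the space $C^\la(\tG_0/\wt N_0,E)$ is $\mf h'$-acyclic. So $0\to\mathsf Z^q\to\mathsf C^q\to\mathsf Z^{q+1}\to0$ is exact on finite models. The connecting map followed by $\iota_q$ equals $\pm\iota_{q+1}$.

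By (B), the class $\xi_1$ is represented by a cocycle in $J_\partial^{\mf h_1}$. Multiplying by the form defining $\cores$ shows that $\xi_\partial$ comes from $\HH^{i+e_1}(\mathsf Z^{e-e_1}J_\partial)$. Apply $d-i-e_1$ connecting maps. By \eqref{eq:degrees} this number lies between $1$ and $e-e_1$. With $q=i+e-d$, we obtain $b\in\HH^d(\mathsf Z^qJ_\partial)$ such that $\iota_qb=\xi_\partial$, after adjusting the sign, and such that $b$ maps to zero in $\HH^d(\mathsf C^qJ_\partial)$.

By Lemma \ref{lem:vanish}, $t$ kills $\HH^{d+1}(\mathsf Z^qJ_c)$. So $tb$ lifts to some $b'\in\HH^d(\mathsf Z^qJ_\emptyset)$. The image of $b'$ in $\HH^d(\mathsf C^qJ_\emptyset)$ vanishes on the boundary. Hence the image $\xi'$ of $b'$ in $\mathsf Z^q\mathbf H$ lies in $\mathsf C^q\mathbf H_!=\mathbf H_!^{\oplus l}$. Put $\xi=t\xi'$.

The chain map $\theta$ kills the coboundaries in degree $d$. It therefore defines a continuous $\tG_0$-map from $\wt\HH^d$ to the cocycles in $\wt\Pi^d$. This induces a continuous map $\sigma:\mathsf Z^q\mathbf H\to\HH^d(\mathsf Z^qJ_\emptyset)$, which sends the image of any class $b''$ to $tb''$. For each operator $g$ in the statement we get $\sigma(g\xi)=gt^2b'$, and the boundary restriction of this class maps to $gt^3\xi_\partial$ under $\iota_q$. Extend $\lambda_0$ continuously to $\HH^i(\mf n,A_G^\la)$. Let $\lambda$ be the composite of $\sigma$, boundary restriction, $\iota_q$, $\ev$ and $\lambda_0$, extended to $\mathsf C^q\mathbf H$ by Hahn--Banach.
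\end{proof}

\section{Flags in families}\label{sec:flags}

This section is independent of the previous two, and has its own notation. Let $K/\Q_p$ be finite, with uniformiser $\varpi$, and fix $0<a_1<\dots<a_{r-1}<m$. Let $V$ be an $m$-dimensional representation of $\Gal_K$. A \emph{flag of type $(a_j,\Delta_j)$} on $V$ is a chain of saturated sub-$(\varphi,\Gamma_K)$-modules $D_j\subset\Drig(V)$ of ranks $a_j$ admitting nonzero maps $\mc R(\Delta_j)\to\det D_j$. We allow a finite extension of scalars. By \cite[\S6.2]{KPX}, the last condition says that $\det D_j$ has the form given in Theorem \ref{thm:main}(1).

Fix the following data:
\begin{itemize}
\item a reduced affinoid $E$-algebra $R$, with its supremum norm;
\item a map of profinite groups $\Gal_K\to\mc G$ and a continuous pseudocharacter $\tr:\mc G\to R$ of dimension $m$;
\item continuous multiplicative maps $\Delta_j:\mc O_K\setminus\{0\}\to R$, with $u_j=\Delta_j(\varpi)$ of norm at most $1$.
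\end{itemize}
Put $u=\prod_ju_j$. Each $y\in\Sp R$ gives a semisimple representation $\rho_y$ of $\mc G$. Call $y$ \emph{flagged} if $u(y)\ne0$ and $\rho_y|_{\Gal_K}$ has a flag of type $(a_j,\Delta_{j,y})$. Call $y$ \emph{$L$-good} if, in addition, $|u(y)|\ge p^{-L}$ and the Sen weights of each $\bigwedge^{a_j}\Drig(\rho_y)\otimes\mc R(\Delta_{j,y}^{-1})$ are integers in $[-L,L]$.

\begin{theorem}\label{thm:interp}
Let $y_0\in\Sp R$ satisfy $u(y_0)\ne0$. Suppose there are constants $c,C>0$ and $e\ge1$, and, for infinitely many positive integers $L$, a finite-dimensional quotient $R_L$ of $R$ with an algebra norm $\|\cdot\|_L\le C\|\cdot\|$, such that:
\begin{enumerate}
\item[(a)] the points of $R_L$ are $L$-good, and the $e$-th power of its nilradical is zero;
\item[(b)] $\|u^{-1}\|_L\le p^L$;
\item[(c)] $|f(y_0)|\le C\max(\|f\|_L,\,p^{-cL}\|f\|)$ for all $f\in R$.
\end{enumerate}
Then $y_0$ is flagged.
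\end{theorem}

The equations for the existence of a flag live on $\{u\ne0\}$ and may have essential singularities along $u=0$. So (c) cannot be applied to them directly.

\subsection{From pseudocharacters to representations}
We pass to a space of framed representations, as in \cite{Pr,WE}, and return by a bounded Reynolds operator.

\begin{lemma}\label{lem:rey}
There are an affinoid $R$-algebra $S$, a continuous representation $V$ of $\mc G$ on $S^m$ with trace $\tr$, and a bounded $R$-linear map $\Rey:S\to R$ with the following properties. We have $\Rey(1)=1$. If $f$ vanishes at all points $s$ above $y$ for which $V_s$ is semisimple, then $\Rey(f)(y)=0$.
\end{lemma}
\begin{proof}
Let $\mc E$ be the quotient of $R[\mc G]$ by the kernel of the trace form. At each geometric generic point of $R$, the pseudocharacter comes from a representation. Choose finitely many $g_i\in\mc G$ spanning the images of the group algebra in these representations. Then $a\mapsto(\tr(ag_i))_i$ embeds $\mc E$ in a finite free $R$-module. So $\mc E$ is finite over $R$, and $\mc G\to\mc E$ is continuous. We may assume that the $g_i$ span $\mc E$.

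Let $\mathbf X=(\mathbf X_i)$ be generic $m\times m$ matrices. Let $S$ be the quotient of $R\langle p^{2m}\mathbf X\rangle$ by the equations saying that $g_i\mapsto\mathbf X_i$ defines a trace-preserving $R$-algebra map on $\mc E$.

On $R[\mathbf X]$, apply the Reynolds operator for conjugation by $\GL_m$. The invariants are polynomials in traces of words \cite{Pr}, which we evaluate using $\tr$. This defines $\Rey:R[\mathbf X]\to R$, and $\Rey(f)(y)$ is the average of $f_y$ over the closed orbit $O_y$ of $(\rho_y(g_i))_i$. On polynomials of degree at most $l$, the Reynolds operator is
\[
\prod_{j\in[-l,-1]\cup[m,m+l-1]}\frac{\mc C(j)}{j(j-1)\cdots(j-m+1)} ,
\]
since this kills each nontrivial highest weight that occurs. The denominator has valuation at most $2m(l+m)$, and $O_y$ contains an integral point. So $\Rey$ extends boundedly to $R\langle p^{2m}\mathbf X\rangle$.

The analytification of $O_y$ is reduced. Hence a function on the polydisc that vanishes at the points of $O_y$ is a limit of polynomials vanishing on $O_y$, and its average is zero. This shows that $\Rey$ factors through $S$ and has the stated property.
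\end{proof}

\subsection{Periods on an annulus}
Let $\chi_j:\Gal_K\to S^\times$ agree with $\Delta_j$ on $\mc O_K^\times$ and send $\varpi$ to $1$. Put $\mc D_j=\Drig(\bigwedge^{a_j}V\otimes\chi_j^{-1})$, as in \cite[Theorem 2.2.17]{KPX}. We regard it as a finite projective module over the Robba ring of $\Q_p$ with coefficients in $S$ and variable $T$.

Let $\Phi(T)$ be the minimal polynomial of $\zeta-1$, where $\zeta$ is a root of unity of large $p$-power order. An interval as a superscript denotes sections over the annulus on which $\deg\Phi\cdot v_p(T)$ lies in that interval. Put
\[
I=[p^{-2},p^2],\qquad J=[p^{-1},p],\qquad B_j=\mc D_j^I .
\]
All Banach modules below are direct summands of orthonormalisable ones. The restriction $\res:B_j\to\mc D_j^J$ is completely continuous.

Let $K_0$ be the maximal unramified subfield of $K$. Put $\mathbf u_j=(u_j,1,\dots,1)\in K_0\otimes S$, and choose $\mathbf u_j'$ with $\mathbf u_j\mathbf u'_j=u$. Let $s\in\Sp S$ satisfy $u(s)\ne0$. A \emph{period} at $s$ is a $\Gamma_K$-invariant $\omega\in B_j(s)$ with $\varphi\omega=\mathbf u_j\omega$ on $I\cap p^{-1}I$. This equation continues $\omega$ to the Robba ring. So periods are the same as maps $\mc R(\Delta_{j,s})\to\bigwedge^{a_j}\Drig(V_s)$, and they form a space whose dimension is bounded independently of $s$.

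The restriction $B_j\to\mc D_j^{J/p}\oplus\mc D_j^{pJ}$ has a bounded $S$-linear left inverse $\sigma$. For a free module, take the nonnegative powers of $T$ from the first component and the negative powers from the second; then pass to a direct summand. Define an operator $\mc D_j^J\to B_j$, of degree one in a variable $z$, by
\[
\Ex(z)\omega=\sigma\big(z\mathbf u_j'\varphi\omega,\ \psi(\mathbf u_j\omega)\big),
\]
where $\psi$ is the usual left inverse of $\varphi$. For $\omega\in B_j$ and $\omega'=(\varphi-\mathbf u_j)\omega$ we have
\begin{equation}\label{eq:ex}
\omega-\Ex(z)\res\omega=\sigma\big((1-zu)\omega-z\mathbf u_j'\omega',\ \psi\omega'\big).
\end{equation}

\begin{lemma}\label{lem:proj}
There are constants $b,C_0$ and, for large $L$, completely continuous endomorphisms $P_{j,L}(w)$ of $B_j\widehat\otimes_S S\langle p^Lw\rangle$ of norm at most $p^{C_0L}$, with the following property. If $s$ lies above an $L$-good point, then the specialisation of $P_{j,L}$ at $s$ and $w=1/u(s)$ has rank at most $b$ and fixes every period.
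\end{lemma}
\begin{proof}
Put $q=\Phi^{p+1}/(pT^{\deg\Phi})$. On the circle with parameter $x$, its Gauss valuation is $(p+1)\min(x,1)-1-x$. So $|q|\le1$ on $J$, and $|q|\ge p^{1/2}$ at both ends of $I$. It follows that $\res$ has norm $O(p^{-2L})$ on $q^{4L}B_j$.

There are $S$-linear projectors $\pr_L$ of $B_j$ onto $q^{4L}B_j$ with norms bounded independently of $L$. Indeed, for the ring of the annulus over $\Q_p$, every closed subspace has a projector of norm at most $p$. Now extend scalars and pass to a direct summand. Thus $\Ex(w)\res\pr_L$ has norm $O(p^{-L})$.

Let $\nabla$ be the infinitesimal generator of $\Gamma_K$, a bounded operator on $B_j$. Let $b$ bound the $S$-ranks of the Sen modules $B_j/\Phi B_j$. Put
\[
P_{j,L}(w)=\big(1-\Ex(w)\res\pr_L\big)^{-1}\Ex(w)\res\,(1-\pr_L)\prod_{0<|i|\le(4p+5)L}(1-\nabla/i)^b .
\]
Its norm is $p^{O(L)}$, because $v_p(l!)\le l$. It fixes periods, by \eqref{eq:ex} and because $\nabla$ kills them.

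Finally, $1-\pr_L$ factors through $B_j/\Phi^{4(p+1)L}B_j$. On the $i$-th graded piece of this quotient, $\nabla$ acts as the Sen operator plus $i$. At $s$ its eigenvalues are therefore integers between $-(4p+5)L$ and $(4p+5)L$, each of total multiplicity at most $b$. So the product has rank at most $b$ on this quotient.
\end{proof}

\subsection{Elimination with bounds}
\begin{proposition}\label{prop:division}
Suppose that $u(y_0)\neq0$ and that $y_0$ is not flagged. There is a constant $C_1$ with the following property. For every integer $h\ge1$ there is $f\in R\langle p^hz\rangle$ with $f(y_0,z)=1$ such that, for all sufficiently large $L$, some $g_L\in R\langle p^hz,p^Lw\rangle$ of norm at most $p^{C_1L}$ satisfies
\[
f(y,z)=(1-zu(y))\,g_L(y,z,1/u(y))\qquad\text{for every $L$-good $y$.}
\]
\end{proposition}
The essential point is that $C_1$ does not depend on $h$.
\begin{proof}
\emph{Step 1: linearising the equations of a flag.} For $i\le j$ consider the equivariant bilinear Pl\"ucker maps
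\[
\beta_{ij}(\omega,\omega')=\sum_a(e_a^*\lrcorner\,\omega)\otimes(e_a\wedge\omega'),
\]
where $(e_a)$ is a basis of $V$. They induce bounded bilinear maps on $B_i\times B_j$. Over a field, nonzero multivectors $\omega_j$ are the Pl\"ucker vectors of a flag exactly when all $\beta_{ij}(\omega_i,\omega_j)$ vanish. The Robba ring of $K$ at $s$ is a product of B\'ezout domains permuted transitively by $\varphi$. So $V_s$ has a flag exactly when these equations have a solution in nonzero periods over a finite extension. The flag is then given by $D_j=\ker(-\wedge\omega_j)$.

Given a solution for $V_s$, its leading terms for a Jordan--H\"older filtration form a solution for the semisimplification of $V_s$. Hence there is no solution at any $s$ above $y_0$.

For $l\ge2$ put $\mathbf B=\widehat\bigotimes_jB_j^{\widehat\otimes l}$, with tensor products over $S$. Let $\Xi:\mathbf B\to\mathbf B'$ be the bounded $S$-linear map with the following components:
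\begin{itemize}
\item $\varphi-\mathbf u_j$ and $\gamma-1$ in each tensor slot, for finitely many topological generators $\gamma$ of $\Gamma_K$;
\item $\pi-1$ for each permutation $\pi$ of slots with the same index $j$;
\item $\beta_{ij}$ on each pair of slots.
\end{itemize}
If $u(s)\neq0$, the kernel of $\Xi(s)$ is dual to the part of degree $(l,\dots,l)$ of the coordinate ring of the period spaces modulo the Pl\"ucker quadrics. It is nonzero if $V_s$ has a flag. Otherwise it vanishes for large $l$, by the Nullstellensatz.

The bound on $l$ is uniform. Indeed, systems of quadrics in boundedly many variables form a noetherian family, and the vanishing loci form an increasing sequence of open subsets. Fix $l$ so that $\Xi(s)$ is injective for all $s$ above $y_0$. This choice does not involve $h$.

\emph{Step 2: a left inverse near $y_0$.} Work over $\bar S=S\langle p^hz\rangle/(1-zu)$. Let $\mc K$ be the tensor product of the operators $\Ex(z)\res$ in all slots. It is completely continuous. By \eqref{eq:ex} and a telescoping sum, $1-\mc K$ factors through $\Xi$. Approximate $\mc K$ by a map of finite rank and invert a geometric series. We obtain bounded maps with
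\[
\Xi'\Xi=1-\beta\alpha,\qquad\alpha:\mathbf B_{\bar S}\to\bar S^{\oplus k},\quad\beta:\bar S^{\oplus k}\to\mathbf B_{\bar S}.
\]
So the cokernel $\mc N$ of the transpose of $\Xi$ on continuous $\bar S$-duals is generated by the $k$ components of $\alpha$. These duals are summands of modules of bounded sequences, so their formation commutes with specialisation at a point.

If $s$ lies above $y_0$, then $\Xi(s)$ is injective, and it has closed image by the displayed identity. Thus $\mc N(s)=0$ by Hahn--Banach. By Nakayama's lemma, some $f_0\in1+\mf m_{y_0}\bar S$ kills $\mc N$. Then $f_0\alpha$ factors through $\Xi$, and hence so does $f_0\cdot\mathrm{id}$. Lift to $S\langle p^hz\rangle$, keeping $f_0\equiv1$ modulo $\mf m_{y_0}$. Multiplication by $1-zu$ is injective with closed image, so we obtain bounded operators $\Xi''$ and $\Psi$ with
\begin{equation}\label{eq:parametrix}
f_0\cdot\mathrm{id}=\Xi''\Xi+(1-zu)\Psi .
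\end{equation}

\emph{Step 3: a characteristic polynomial.} Let $\mathbf P_L$ be the tensor product of the $P_{j,L}$ in all slots. Its norm is at most $p^{C_0lrL}$, and its rank at the specialisations in Lemma \ref{lem:proj} is at most $b'=b^{lr}$. Let $c_i\in S\langle p^hz,p^Lw\rangle$ be the coefficients of the Fredholm determinant $\det(1-X\mathbf P_L\Psi)$, and put
\[
g=-\sum_{i=1}^{b'}c_i\,f_0^{\,b'+1-i}(1-zu)^{i-1}.
\]
Then $\|g\|\le C(h)p^{b'C_0lrL}$, with $C(h)$ independent of $L$.

Let $s$ be a semisimple point above an $L$-good point, and specialise at $s$ and $w=1/u(s)$. The periods of a flag give a nonzero vector killed by $\Xi$ and fixed by $\mathbf P_L$. By \eqref{eq:parametrix}, it is an eigenvector of $\mathbf P_L\Psi$ with eigenvalue $f_0/(1-zu)$, for each $z\ne1/u(s)$. This operator has rank at most $b'$. So $f_0^{b'+1}=(1-zu)g$ at this specialisation. Apply $\Rey$ coefficientwise, and take $f=\Rey(f_0^{b'+1})$, $g_L=\Rey(g)$ and $C_1=b'C_0lr+1$.
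\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:interp}]
Suppose that $y_0$ is not flagged. Fix $h$, and take $f$ and $g_L$ from Proposition \ref{prop:division}. By (b) we may substitute $w=u^{-1}\in R_L$. By (a), the $e$-th power of $f-(1-zu)g_L(z,u^{-1})$ vanishes in $R_L\langle p^hz\rangle$. So for large $L$,
\[
f^e=(1-zu)g\quad\text{in }R_L\langle p^hz\rangle,\qquad\|g\|_L\le p^{C_2L},
\]
where $C_2=eC_1+1$ is independent of $h$. Write $f^e=\sum f_iz^i$ and put $G_k=\sum_{i\le k}f_iu^{k-i}\in R$. The image of $G_k$ in $R_L$ is the coefficient of $z^k$ in $g$. Hence
\[
\|G_k\|_L\le p^{C_2L-hk},\qquad\|G_k\|\le\|f^e\|,\qquad G_k(y_0)=u(y_0)^k.
\]
Take $k=\lceil(C_2+c)L/h\rceil$. Then (c) gives $k\,v_p(u(y_0))\ge cL-O(1)$. Letting $L\to\infty$, we find $(C_2+c)\,v_p(u(y_0))\ge ch$. This is false for large $h$.
\end{proof}

\section{The unitary group in middle degree}\label{sec:unitary}

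We return to the notation of \S\ref{sec:shift}. For a character $\wt\delta$ of $\wt Z^+$, put $\wt\Delta_j=(\wt\delta\circ\wt\nu_j)\eps^{-\wt a_j(\wt a_j-1)/2}$.

\begin{theorem}\label{thm:unitary}
Let $\wt\rho$ be attached to $\wt x:\wt\T\to E$, and let $\wt\delta:\wt Z^+\to E^\times$ be a character. Suppose that $\xi\in(t\mathbf H_!)^{\oplus l}$ and a continuous functional $\lambda$ on $\mathbf H^{\oplus l}$ satisfy $\lambda(TU_z\xi)=\wt x(T)\wt\delta(z)$ for all $T$ and $z$. Then $\wt\rho_v$ has a flag of type $(\wt a_j,\wt\Delta_j)$, and $\lambda(\wt{\mc C}_\tau(X)\xi)=\Sen_\tau(\wt\rho_v)(X)$.
\end{theorem}

\subsection{Classical vectors}
Let $\wt\HH_{\rm cl}\subset\wt\HH^d$ be the sum of the images of $\varinjlim_K\HH^d_c(\wt X_K,\mathsf V^\vee)\otimes\mathsf V$. Here $\mathsf V$ runs over the irreducible algebraic representations of $\tG_p$ with regular highest weight $\mu$. For such coefficients, interior cohomology is cuspidal \cite[\S5]{LS}. So over $\overline\Q_p$ the space $\wt\HH_{\rm cl}$ is a direct sum of representations $\pi_p\otimes\mathsf V$, with $\pi$ cuspidal, on each of which $\wt\T$ acts by scalars.

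By \cite[Theorem 2.3.3]{ACC}, each such eigensystem has an attached representation $\rho_\pi$. It is de Rham at $v$, with weights $h_{\tau,j}=j-1-\mu_{\tau,j}$, and
\[
\mathrm{WD}(\rho_{\pi,v})^{\mathrm{F\text{-}ss}}\simeq\mathrm{rec}(\pi_v\otimes|\det|_v^{(1-2n)/2}).
\]

\begin{lemma}\label{lem:classical}
If a character $\wt\delta:\wt Z^+\to\overline\Q_p^\times$ occurs for the operators $U_z$ on $(\pi_p\otimes\mathsf V)^{\wt N_0}$, then $\rho_{\pi,v}$ has a flag of type $(\wt a_j,\wt\Delta_j)$.
\end{lemma}
\begin{proof}
The space of invariants is $\pi_p^{\wt N_0}\otimes\mathsf V^{\wt N}$, and eigenvectors in the first factor with nonzero eigenvalues survive in the Jacquet module. So some irreducible subquotient of the normalised Jacquet module of $\pi_v$ has a central character $\omega$ such that, with $a=\wt a_j$,
\[
\wt\Delta_j=\Delta_j^{\rm sm}\prod_\tau\tau^{-(h_{\tau,1}+\dots+h_{\tau,a})},\qquad\Delta_j^{\rm sm}=(\omega\circ\wt\nu_j)\,|\cdot|_v^{a(1-2n)/2}.
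\]

Now $\pi_v$ is a subquotient of the representation induced from the segments of its Langlands parameter. By the geometric lemma and \cite[Proposition 9.5]{Ze}, every subquotient of its Jacquet module arises by cutting each segment into $r$ consecutive, possibly empty pieces, with the largest exponents first. The first $j$ pieces span a Weil--Deligne subrepresentation. We obtain a flag in $\mathrm{WD}(\rho_{\pi,v})^{\mathrm{F\text{-}ss}}$ with dimensions $\wt a_j$ and determinants $\Delta_j^{\rm sm}$. Such flags form a projective variety, on which the unipotent part of Frobenius acts. Borel's fixed point theorem gives such a flag in $\mathrm{WD}(\rho_{\pi,v})$ itself.

By \cite{Be}, this flag corresponds to saturated submodules $D_j\subset\Drig(\rho_{\pi,v})$. The $\tau$-weight of $\det D_j$ is a sum of $a$ of the $h_{\tau,i}$, so it is at least $h_{\tau,1}+\dots+h_{\tau,a}$. Hence $\mc R(\wt\Delta_j)$ embeds in $\det D_j$.
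\end{proof}

\subsection{Approximation}
The group $\tG_p$ is a product of general linear groups. Let $K_s\subset\tG_0$ be its principal congruence subgroup of level $p^s$. A \emph{polynomial} will mean a polynomial in $\Q_p$-linear coordinates on the matrix entries. Let $\mathsf B_L$ be the space of $\wt N_0$-invariant vectors in $\wt\HH_{\rm cl}$ whose orbit map on $K_s$ is a polynomial of degree at most $L$. It is finite-dimensional by admissibility. Let $\mathsf B$ be the closure of $\bigcup_L\mathsf B_L$ in the Banach space of $K_s$-analytic vectors of $\wt\HH^d$.

\begin{lemma}\label{lem:approx}
Let $\xi\in t\mathbf H_!$. For every sufficiently large $s$, there are $c>0$ and $\xi_L\in\mathsf B_L$ with $\|\xi-\xi_L\|=O(p^{-cL})$ in the $K_s$-analytic norm.
\end{lemma}
\begin{proof}
The map $\theta_c$ sends every cochain of degree $d$ to a cocycle. It therefore defines a bounded $\tG_0$-map $\alpha:\wt\Pi^d_c\to\wt\HH^d$. We have $\xi=\alpha(\phi)$, where $\phi$ is a tuple of functions in $C^\la(\tG_0/\wt N_0,E)$.

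Let $\Omega\in Z(\wt{\mf g})$ act in highest weight $\mu$ by $\prod_\tau\prod_{a\ne b}(h_{\tau,a}-h_{\tau,b}-1)$, the product being over all factors of $\wt{\mf g}_E$. It kills the algebraic representations of irregular highest weight. We claim that $\Omega$ is surjective on $C^\la(\tG_0/\wt N_0,E)$.

There it acts through a nonzero element of $Z(\wt{\mf m})$. Let $M'\subset\wt M$ be a small uniform open subgroup. The distribution algebra of $M'$ is a domain whose principal one-sided ideals are closed \cite[\S\S3--4]{ST}. By duality, $\Omega$ is surjective on $C^\la(M',E)$. The claim follows because $\tG_0/\wt N_0$ is a trivial $M'$-torsor over a compact manifold. Write $\phi=\Omega\phi'$.

The variety $\tG_p/\wt N$ is quasi-affine. So a right $\wt N$-invariant polynomial map embeds $\tG_0/\wt N_0$ as a compact submanifold of a $\Q_p$-vector space. Extend $\phi'$ to a locally analytic function on that space. Cover the submanifold by finitely many disjoint balls, such that the Taylor series on each converges on a strictly larger ball, and truncate these series. For large $s$, each rigid analytic coset of $K_s$ maps into one ball. We obtain $\wt N_0$-invariant functions $\phi'_L$, polynomial of degree at most $L$ on each coset, with $\|\phi'-\phi_L'\|=O(p^{-cL})$ in the analytic norm.

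The cocycle $\theta_c(\Omega\phi'_L)$ is locally algebraic and involves only regular weights. So $\xi_L=\alpha(\Omega\phi'_L)$ lies in $\mathsf B_L$. Both $\alpha$ and $\Omega$ are bounded for the analytic norms.
\end{proof}

\subsection{Proof of Theorem \ref{thm:unitary}}
Fix $s\ge2$ so that Lemma \ref{lem:approx} applies to all components of $\xi$. We verify the hypotheses of Theorem \ref{thm:interp}, with $K=F_v$, $m=2n$ and $\mc G=\Gal_{F,\Sigma}$.

\emph{The algebra $R$.} Let $\mathsf H^\circ$ be the unit ball in the closure of $\wt\HH_{\rm cl}$ in $\wt\HH^d$. Let $\T'$ be the closure of the image of $\wt\T$ in its compact ring of $\tG_0$-endomorphisms. By \cite[Example 2.32 and \S3]{Che}, the $\rho_\pi$ glue to a continuous determinant over $\T'$, and $\T'$ is a reduced, complete, semilocal noetherian ring.

As in \cite{Pan}, the action of $\T'$ on $\mathsf B$ is analytic. Indeed, let $\mc A^\circ$ be the unit ball of the rigid analytic functions on $K_s$. The group $K_{s+1}$ acts trivially on $\mc A^\circ/p$ on both sides. So orbit maps embed $\mathsf B^\circ/p$ in $(\mathsf H^\circ/p)^{K_{s+1}}\otimes\mc A^\circ/p$, and the first factor is finite. Let $\wt Z_0$ be the group of units of $\wt Z^+$. It follows that $\T'$ and $\wt Z_0$ act on $\mathsf B^\circ/p$ through finite discrete quotients. Their actions therefore extend to the algebras $R'$ and $R''$ of large affinoids in the standard exhaustions of the generic fibres of $\T'$ and $\mc O[[\wt Z_0]]$.

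For $z=\wt\nu_j(\varpi)$, conjugation by $z^{-1}$ maps $K_s\cap\wt N$ into $\wt N_0$, fixes $\wt M$, and maps the opposite unipotent part of $K_s$ into itself. By the Iwahori decomposition, $u_j=U_z$ preserves $\mathsf B_L$ and has norm at most $1$ on $\mathsf B$. Thus the reduced affinoid algebra
\[
R=(R'\widehat\otimes R'')\langle u_1,\dots,u_{r-1}\rangle
\]
acts on $\mathsf B$. It carries a pseudocharacter and the maps $\wt\Delta_j$. The operators $TU_z$ span a dense subalgebra of $R$. So $f\mapsto\lambda(f\xi)$ is a point $y_0\in\Sp R$, with $\rho_{y_0}=\wt\rho$ and $u(y_0)\ne0$.

\emph{Bounding $u^{-1}$.} On locally algebraic vectors, each $g\in\tG_p$ acts as a product $g_{\rm alg}g_{\rm sm}$ of commuting algebraic and smooth actions. By Mahler's expansion, a polynomial of degree at most $L$ that is bounded by $1$ on $\Z_p$-points has coefficients bounded by $p^L$. So on $\mathsf B_L$ the analytic norm and the unitary norm differ by a factor of at most $p^L$. Also, $g_{\rm alg}$ is evaluation of the polynomial orbit map at $g$. Hence, for fixed $g$, both $g_{\rm alg}$ and $g_{\rm sm}=g\,g_{\rm alg}^{-1}$ have norm $p^{O(L)}$ on $\mathsf B_L$.

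Put $K'=K_s\wt N_0$ and $z=\prod_{0<j<r}\wt\nu_j(\varpi)$. On $\mathsf B_L$ we have $u=z_{\rm alg}\mathsf u$, where $\mathsf u=[K'zK']$ acts through the smooth action. Apply Bernstein's stabilisation theorem \cite{Bu} to the regular representation. It gives an integer $m_0$ and an element $\mathsf h$ of the Hecke algebra of $K'$ with $\mathsf h\mathsf u^{m_0+1}=\mathsf u^{m_0}$. Neither depends on $L$. So $u$ is invertible on $u^{m_0}\mathsf B_L$, and its inverse $\mathsf hz_{\rm alg}^{-1}$ has norm $p^{O(L)}$.

\emph{The hypotheses.} For a large fixed integer $C'$, let $R_{C'L}$ be the image of $R$ in the endomorphisms of $u^{m_0}\mathsf B_L$, with the operator norm. We have just proved (b).

Over $\overline\Q_p$, the space $\mathsf B_L$ is a direct sum of spaces $\pi_p^{K'}\otimes\mathsf V^{\wt N}$ with weights $O(L)$. On each of them $R$ acts through endomorphisms of $\pi_p^{K'}$, whose dimension is bounded independently of $\pi$ \cite{Ber}. Together with Lemma \ref{lem:classical} and (b), this proves (a). Condition (c) follows from Lemma \ref{lem:approx} and the identity
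\[
f(y_0)u(y_0)^{m_0}=\lambda(fu^{m_0}\xi_L)+\lambda(fu^{m_0}(\xi-\xi_L)).
\]
Theorem \ref{thm:interp} now gives the flag.

\emph{Sen weights.} Apply Lemma \ref{lem:rey} over $R'$, and apply $\Rey$ to the $\tau$-Sen polynomial of the resulting family. This gives a polynomial in $R'[X]$ specialising to $\Sen_\tau(\rho_{y,v})$ at each point $y$. It acts as $\wt{\mc C}_\tau(X)$ on every $\mathsf B_L$, hence on $\mathsf B$. Apply this equality to $\xi$, and then apply $\lambda$. \qed

\section{Paraboline Galois representations}\label{sec:final}

By Lemmas \ref{lem:interior}(1) and \ref{lem:generic}, Theorem \ref{thm:main} is a special case of the following statement.

\begin{theorem}\label{thm:general}
Suppose that $(\rho,\delta)$ occurs in $\mc H^i_Q$ with an interior eigenvector $\bar\eta$, and that $\rho$ is generic at some $\ell$. Then the conclusions of Theorem \ref{thm:main} hold.
\end{theorem}
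\begin{proof}
For $s\in\Z_p$ put $\chi=\langle\eps\rangle^s$, where $\langle\eps\rangle$ is the projection of $\eps$ to $1+2p\Z_p$. Multiplication by $\chi\circ\det$ is an automorphism of $A_G$ and of $A_{G,c}$ that twists the adelic action. It takes $\bar\eta$ to an interior eigenvector for $(\rho\chi,\delta\cdot\chi\circ\det)$. The corresponding eigensystem $\wt x$ of $\wt\T$ has attached representation
\[
\wt\rho=\rho\chi\oplus\rho'\chi^{-1}.
\]
For all but finitely many $s$ this representation is generic at $\ell$, so that $\wt x(t)\ne0$. We consider only such $s$.

Let $\lambda_0$ be a continuous functional with $\lambda_0(\bar\eta)=1$. Apply Theorem \ref{thm:shift} to the twisted class, and divide $\lambda$ by $\wt x(t)^3$. Then Theorem \ref{thm:unitary} applies with $\wt\delta=\kappa\cdot\delta\cdot\chi\circ\det$.

\emph{The flag.} By Lemma \ref{lem:centre}, the scalars of $\GL(W')$ act on $\bar\eta$ through $\det\rho'_v\cdot\eps^{n(2n-1)-n(n-1)/2}$. For every $a$ we have
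\[
n(2n-1)-\tbinom n2-n(n-a)-\tbinom{a+n}2=-\tbinom a2 .
\]
Put $b_j=\wt a_j-a_j\in\{0,n\}$. Comparing with \eqref{eq:Delta} gives
\[
\wt\Delta_j=\Delta_j\,(\det\rho_v')^{b_j/n}\,\chi^{a_j-b_j}.
\]

Fix one embedding $\tau$. Choose $s$ outside the countable $\Q$-span of $1$, the $\tau$-Sen weights of $\rho_v$ and $\rho'_v$, and the $\mathrm{wt}_\tau(\Delta_j)$. Let $(\wt D_j)$ be the flag given by Theorem \ref{thm:unitary}. Write $D_j(\chi)$ for the intersection of $\wt D_j$ with $\Drig(\rho_v\chi)$, which is saturated. Write $D'_j(\chi^{-1})$ for the image of $\wt D_j$ in $\Drig(\rho'_v\chi^{-1})$. If their ranks are $a$ and $b$, then $a+b=a_j+b_j$ and
\[
\mc R(\wt\Delta_j)\hookrightarrow\det\wt D_j=\det D_j\otimes\det D'_j\otimes\mc R(\chi^{a-b}).
\]
Modulo $\Z$, the weights of $\det D_j$ and $\det D_j'$ are sums of Sen weights of $\rho_v$ and $\rho'_v$. The choice of $s$ therefore forces $a-b=a_j-b_j$. So $a=a_j$ and $b=b_j$.

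Thus $D'_j$ is either zero or a submodule of full rank in $\Drig(\rho'_v)$. In both cases $\det D'_j$ embeds in $\mc R((\det\rho'_v)^{b_j/n})$. Cancelling gives $\mc R(\Delta_j)\hookrightarrow\det D_j$ for $0<j<r$. The case $j=r$ is Lemma \ref{lem:centre}.

\emph{The infinitesimal character.} After undoing the twist, Theorems \ref{thm:shift} and \ref{thm:unitary} give
\[
\lambda_0\big(\mc C_\tau(X+s)\,\mc C'_\tau(X-s-n)\bar\eta\big)=\Sen_\tau(\rho_v)(X+s)\,\Sen_\tau(\rho_v')(X-s).
\]
This holds for infinitely many $s$, so it is an identity in the independent variables $X+s$ and $X-s$. The leading coefficient in $X-s$ gives $\lambda_0(\mc C_\tau(X)\bar\eta)=\Sen_\tau(\rho_v)(X)$. The functionals $\lambda_0$ with $\lambda_0(\bar\eta)=1$ separate the points of the Hausdorff quotient, so (2) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Part (2) is immediate. If $Q_v$ is the Borel subgroup, then $\Delta_j/\Delta_{j-1}=\delta_j\eps^{1-j}$, which gives the triangulation. On $N_0$-invariant vectors, $\mc C_\tau$ acts through its Harish-Chandra projection to the torus. So it acts on $\bar\eta$ by $\prod_j(X-\mathrm{wt}_\tau(\delta_j)-j+1)$, which gives the weights.
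\end{proof}

To recover \cite[Theorem 1.1]{McD}, let $Q$ be the Borel subgroup at every place. By \cite[Proposition 4.9]{Fu}, the module defining the eigenvariety $\mc E^i(K^p)_{\mf m}$ is the finite slope part of the Hausdorff quotient of $(\mc H^i_Q)_{\mf m}$. Our operators $U_z$ are normalised as in \cite{McD}. So for each point $(x,\delta)$ of the eigenvariety, the pair $(\rho_x,\delta)$ occurs in $\mc H^i_Q$. If $\mf m$ is non-Eisenstein then $\rho_x$ is absolutely irreducible, and Corollary \ref{cor:main}(1) applies at every $v\mid p$.

\subsection{Remaining questions}
We expect Theorem \ref{thm:main} to hold for every $\rho$, every CM field and every $p$, but we have not proved this. For reducible $\rho$ we obtain only Theorem \ref{thm:general}. The hypothesis on $F$ and $p$ is the one in \cite{McD}; it provides the Galois representations for $\tG$ and their local--global compatibility at $v$. We do not prove the converse, that a flag forces occurrence in a Jacquet module. Nor do we address the deformation-theoretic question in \cite[\S6]{McD} about maps to the trianguline variety, whose points of regular weight are described by Qian \cite{Qi}.

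\begin{thebibliography}{AHTW}\small
\bibitem[ACC+]{ACC} P. Allen, F. Calegari, A. Caraiani, T. Gee, D. Helm, B. Le Hung, J. Newton, P. Scholze, R. Taylor, J. Thorne, \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).
\bibitem[AHTW]{AHTW} L. A'Campo, B. Hevesi, J. Thorne, D. Whitmore, \emph{Local-global compatibility of automorphic Galois representations over CM fields at $p$}, arXiv:2607.11763.
\bibitem[BW]{BW} D. Barrera Salazar, C. Williams, \emph{Parabolic eigenvarieties via overconvergent cohomology}, arXiv:2007.11334.
\bibitem[Be]{Be} L. Berger, \emph{\'Equations diff\'erentielles $p$-adiques et $(\varphi,N)$-modules filtr\'es}, Ast\'erisque 319 (2008).
\bibitem[Ber]{Ber} J. Bernstein, \emph{All reductive $p$-adic groups are tame}, Funct. Anal. Appl. 8 (1974).
\bibitem[BD]{BD} C. Breuil, Y. Ding, \emph{Bernstein eigenvarieties}, arXiv:2109.06696.
\bibitem[Bu]{Bu} C. Bushnell, \emph{Representations of reductive $p$-adic groups: localization of Hecke algebras and applications}, J. London Math. Soc. 63 (2001).
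\bibitem[CS]{CS} A. Caraiani, P. Scholze, \emph{On the generic part of the cohomology of non-compact unitary Shimura varieties}, Ann. of Math. 199 (2024).
\bibitem[Che]{Che} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, in Automorphic forms and Galois representations, vol. 1, Cambridge, 2014.
\bibitem[DPS]{DPS} G. Dospinescu, V. Pa\v{s}k\=unas, B. Schraen, \emph{Infinitesimal characters in arithmetic families}, arXiv:2012.01041.
\bibitem[Em]{Em} M. Emerton, \emph{Jacquet modules of locally analytic representations of $p$-adic reductive groups I}, Ann. Sci. \'ENS 39 (2006).
\bibitem[Fu]{Fu} W. Fu, \emph{A derived construction of eigenvarieties}, arXiv:2110.04797.
\bibitem[Han]{Han} D. Hansen, \emph{Universal eigenvarieties, trianguline Galois representations, and $p$-adic Langlands functoriality}, J. reine angew. Math. 730 (2017).
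\bibitem[HL]{HL} R. Hill, D. Loeffler, \emph{Emerton's Jacquet functors for non-Borel parabolic subgroups}, Doc. Math. 16 (2011).
\bibitem[Hu]{Hu} S. Huang, \emph{Families of paraboline $(\varphi,\Gamma_K)$-modules}, arXiv:2304.06525.
\bibitem[IM]{IM} J. Ivan\v{c}i\'c, V. McDonald, \emph{Infinitesimal characters for the completed cohomology of $\GL_n$ over CM fields}, arXiv:2605.03519.
\bibitem[KPX]{KPX} K. Kedlaya, J. Pottharst, L. Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).
\bibitem[Ki]{Ki} M. Kisin, \emph{Overconvergent modular forms and the Fontaine--Mazur conjecture}, Invent. Math. 153 (2003).
\bibitem[LS]{LS} J.-S. Li, J. Schwermer, \emph{On the Eisenstein cohomology of arithmetic groups}, Duke Math. J. 123 (2004).
\bibitem[Liu]{Liu} R. Liu, \emph{Triangulation of refined families}, Comment. Math. Helv. 90 (2015).
\bibitem[McD]{McD} V. McDonald, \emph{Eigenvarieties over CM fields and trianguline representations}, arXiv:2504.18319.
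\bibitem[NT]{NT} J. Newton, J. Thorne, \emph{Torsion Galois representations over CM fields and Hecke algebras in the derived category}, Forum Math. Sigma 4 (2016).
\bibitem[Pan]{Pan} L. Pan, \emph{A note on some $p$-adic analytic Hecke actions}, preprint, 2020.
\bibitem[Pr]{Pr} C. Procesi, \emph{The invariant theory of $n\times n$ matrices}, Adv. Math. 19 (1976).
\bibitem[Qi]{Qi} L. Qian, \emph{The local companion points conjecture}, arXiv:2510.00281.
\bibitem[ST]{ST} P. Schneider, J. Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. 153 (2003).
\bibitem[Sch]{Sch} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).
\bibitem[WE]{WE} C. Wang-Erickson, \emph{Algebraic families of Galois representations and moduli spaces}, Math. Ann. 371 (2018).
\bibitem[Ze]{Ze} A. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'ENS 13 (1980).
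\end{thebibliography}
\end{document}
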